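# The compressible Euler limit for renormalized solutions of the hard-sphere Boltzmann equation in a slab

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the full compressible Euler system from DiPerna–Lions solutions of the hard-sphere Boltzmann equation with one space variable and three velocity variables. The initial data need only converge in relative entropy. No smallness, regularity, higher moment bound or local energy conservation is assumed for the Boltzmann solutions. The limit holds for shock-free Euler flows of any amplitude, including flows with contact discontinuities and centred rarefaction waves. It holds on the circle, and between Maxwell walls with arbitrary accommodation. In the same geometry we obtain the acoustic limit with its optimal scaling, and we prove that renormalized solutions have locally integrable collision terms.

## 1. Introduction

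### 1.1 Previous results

Bardos, Golse and Levermore [BGL] proposed to derive the equations of fluid mechanics from the renormalized solutions of DiPerna and Lions [DL], using only the physical bounds. This has been done for the incompressible Navier–Stokes–Fourier system [GS1, GS2, LeM] and the incompressible Euler equations [LM, SR1]. Domains with Maxwell walls were treated by Masmoudi and Saint-Raymond [MS, SR2] and by Jiang and Masmoudi [JM]. All these results concern vanishing fluctuations around a constant Maxwellian.

The compressible Euler limit, where the fluctuations have size one, has remained open in this framework [SR2, Chapter 6]. Renormalized solutions are not known to conserve energy locally. Moreover, the energy flux is cubic in the velocity and is not controlled by the entropy.

The closest result is the acoustic limit of Jiang, Levermore and Masmoudi [JLM]. It requires fluctuations of size $\delta_\varepsilon=O(\sqrt\varepsilon)$, where $\varepsilon$ is the Knudsen number. They state the case of arbitrary $\delta_\varepsilon\to0$ as an open problem, and as a necessary step towards the compressible Euler limit.

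The known derivations of compressible Euler from the Boltzmann equation construct solutions near a prescribed profile. See [N, Ca, GJJ] for smooth flows, [GHW, JLT] for boundaries, and [Y, HWWY, CKK] for one-dimensional wave patterns containing weak shocks. Relative entropy proofs exist for isentropic BGK models [BV]. For the non-isothermal BGK model, the recent result [A] assumes uniform bounds on sixth moments, velocity and temperature.

We solve both problems for hard spheres with planar symmetry. The problems without symmetry remain open, and we do not treat shocks.

### 1.2 Setting

Let $\Omega=\mathbb R/\mathbb Z$ (the *periodic case*) or $\Omega=(0,1)$ (the *wall case*). For $x\in\Omega$, $v\in\mathbb R^3$ and $0<\varepsilon\le1$, consider
$$\partial_tf+v_1\partial_xf=\frac1\varepsilon Q(f),\qquad Q=Q^+-Q^-=\iint|v-v_*|\,(f'f'_*-ff_*)\,d\sigma\,dv_*. \tag{1.1}$$
Here $d\sigma$ is the uniform probability on $S^2$, and $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Put
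$$F=ff_*,\qquad F'=f'f'_*,\qquad d\mu=|v-v_*|\,d\sigma\,dv\,dv_*.$$
The collision rate and the entropy production are
$$N=\int F\,d\mu,\qquad D=\frac14\int(F-F')\log\frac F{F'}\,d\mu,\qquad \mathcal D(t)=\frac1\varepsilon\int_0^t\!\!\int_\Omega D.$$

Let $\rho=\int f\,dv$, $\tau=1/\rho$, $\rho\mathbf u=\int vf\,dv$ and $u=\mathbf u_1$. Define
$$P=\int(v_1-u)^2f\,dv,\qquad \rho s=-\int f\log f\,dv-\tfrac32\rho\log(2\pi e),\qquad J=\rho\int(v_1-u)f\log f\,dv.$$
These three quantities are zero where $\rho=0$. We also write
$$M_{\rho,u,\theta}=\frac{\rho\,e^{-|v-ue_1|^2/2\theta}}{(2\pi\theta)^{3/2}},\qquad h(f|M)=\int\Big(f\log\frac fM-f+M\Big)dv,\qquad H=\int_\Omega h\,dx,$$
and $M_{\rm w}=M_{1,0,1}$. A Maxwellian has $s=\frac32\log\theta+\log\tau$ and pressure
$$p(\tau,s)=\tau^{-5/3}e^{2s/3}.$$

**Definition 1.** Let $f_0\ge0$ have mass one and $H(f_0|M_{\rm w})<\infty$. A *solution* is a nonnegative $f\in C([0,\infty);L^1(\Omega\times\mathbb R^3))$ with $f(0)=f_0$ and the following properties.

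* **(S1)** $Q^\pm(f)/(1+f)\in L^1_{\rm loc}$, and $(\partial_t+v_1\partial_x)\log(1+f)=\varepsilon^{-1}Q(f)/(1+f)$ in distributions.
* **(S2)** $\partial_t\rho+\partial_x(\rho u)=0$ weakly, with test functions that need not vanish at the walls.
* **(S3)** There is a measurable family of nonnegative measures $\mathfrak m_t$ on $\Omega$ such that $\partial_t(\rho u)+\partial_x(\rho u^2+P+\mathfrak m)=0$ in distributions on $(0,\infty)\times\Omega$, and
$$H(f(t)|M_{\rm w})+\tfrac12\mathfrak m_t(\Omega)+\mathcal D(t)\le H(f_0|M_{\rm w})\quad\text{for a.e. }t. \tag{1.2}$$

This is the standard class of renormalized solutions with momentum defect measure [LM; SR2, §2.3]. The usual constructions preserve planar symmetry and give a solution for every such $f_0$. See [DL] for the periodic case, and [Ha, Mi] for Maxwell walls at temperature one with any accommodation coefficient in $[0,1]$. The approximate solutions $f^n$ satisfy (S2) and (S3) with no defect, and $\mathfrak m$ is the loss in the weak limit of $\int v_1^2f^n\,dv$.

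We use the boundary condition only through (S2) and (1.2). In particular, the accommodation coefficient may depend on $\varepsilon$ in any way.

We describe Euler flows in the mass variable $y$. A *flow map* $X(t,y)$ satisfies $X(t,0)=0$ and $X(t,1)=1$ in the wall case. In the periodic case $X-y$ is 1-periodic, as are the other fields.

**Definition 2.** A *shock-free Euler flow* on $[0,T_*]$ consists of a Lipschitz flow map $X$ with $X(0,0)=0$ and a function $s_0\in L^\infty$, subject to the following conditions. The fields
$$\tau^E=X_y,\qquad u^E=X_t,\qquad p^E=p(\tau^E,s_0(y)),\qquad\theta^E=\tau^Ep^E$$
satisfy $u^E_t+p^E_y=0$, and:

1. $\tau^E$ is bounded away from zero, and $U=(\tau^E,u^E,\theta^E)\in C([0,T_*];L^2)$;
2. $u^E$ and $p^E$ are Lipschitz on $\{t\ge t_0\}$ for each $t_0>0$;
3. $u^E_y$ is bounded below.

We put $Y(t,\cdot)=X(t,\cdot)^{-1}$, and let $M^E(t,x)$ be $M_{1/\tau^E,u^E,\theta^E}$ evaluated at $(t,Y(t,x))$.

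Every Lipschitz solution of the one-dimensional Euler system for a monatomic gas is of this form, provided it has mass one, positive density and temperature, and zero velocity at the walls. The definition also allows contact discontinuities and centred rarefactions of any strength, as long as there is no vacuum. The Euler velocity is directed along the $x$-axis, but no symmetry in $v$ is required of $f$.

### 1.3 Results

In Theorems 1 and 2 we fix a shock-free Euler flow and a time $T<T_*$.

**Theorem 1 (Euler limit).** *In either case, let $f^\varepsilon$ be any solutions with $H(f_0^\varepsilon|M^E(0))\to0$ as $\varepsilon\to0$. Then*
$$\sup_{t\le T}H(f^\varepsilon(t)|M^E(t))+\mathcal D^\varepsilon(T)\longrightarrow0.$$
*In particular $(1+|v|^2)(f^\varepsilon-M^E)\to0$ in $L^\infty(0,T;L^1)$.*

The Euler temperature need not agree with the wall temperature. Thermal boundary layers of amplitude one are therefore allowed.

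**Theorem 2 (stability, uniformly in $\varepsilon$).** *In the periodic case, suppose that $U$ is Lipschitz. There is a constant $C$, depending only on the Euler flow and $T$, such that every solution satisfies*
$$\sup_{t\le T}H(f(t)|M^E(t))+\mathcal D(T)\le C\big(H(f_0|M^E(0))+\varepsilon\big).$$

**Theorem 3 (acoustic limit with optimal scaling).** *In either case, let $(\hat\rho,\hat u,\hat\theta)$ solve*
$$\hat\rho_t+\hat u_x=0,\qquad\hat u_t+(\hat\rho+\hat\theta)_x=0,\qquad\tfrac32\hat\theta_t+\hat u_x=0,$$
*with bounded initial data, $\int\hat\rho\,dx=0$, and $\hat u=0$ at the walls. Put $M^\delta=M_{1+\delta\hat\rho,\,\delta\hat u,\,1+\delta\hat\theta}$. Let $\delta=\delta_\varepsilon\to0$ at any rate. If solutions $f^\varepsilon$ satisfy $H(f_0^\varepsilon|M^\delta(0))=o(\delta^2)$, then for every $T$,*
$$\sup_{t\le T}H(f^\varepsilon(t)|M^\delta(t))=o(\delta^2).$$

These theorems rest on an estimate that holds for arbitrary data.

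**Theorem 4 (collision count).** *Let $0\le f\in C([0,T];L^1)$ satisfy (S1), with $H(f(t)|M_{\rm w})\le E$ and $\mathcal D(t)\le E$ on $[0,T]$. Let $K\subset\Omega$ be compact and $\kappa>0$. There is $C=C(\kappa,K,T,E)$ such that, for all $t\le T$,*
$$\varepsilon\int_0^t\!\!\int_KN\le\kappa\mathcal D(t)+C\varepsilon,\qquad\int_0^t\!\!\int_K|J|\le\kappa\mathcal D(t)+C\sqrt{\varepsilon\mathcal D(t)}. \tag{1.3}$$
*In particular $Q^\pm(f)\in L^1((0,T)\times K\times\mathbb R^3)$, and (1.1) holds without renormalization.*

Earlier large-data results of this type [Ce, BCP] restrict the kernel, or define $Q$ through cancellations in its weak form. To our knowledge, the integrability is new for hard spheres even at fixed $\varepsilon$.

### 1.4 Method

We multiply the relative entropy by the temperature, as in continuum thermodynamics [D, BF]. This replaces the energy flux by the entropy flux. We then evaluate the Euler fields at the mass coordinate *of the Boltzmann solution*. This replaces the entropy flux by $J$, which vanishes on every Maxwellian.

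Two new estimates control $J$. The first is the scale-invariant inequality $|J|\le C(\sqrt{ND}+D)$, with a universal constant. The second is the bound on $N$ in Theorem 4. The pressure is handled by convexity and a virial term.

Several other ingredients come from earlier work:

* the one-dimensional interaction estimates of Tartar [T] and Bony [B];
* Cercignani's use of $D$ to control transverse relative velocities [Ce];
* the Radon transform structure of $Q^+$ [L, W], and the square-root linearization of [GS2];
* the favourable sign of rarefactions [CFL], and boundary correctors in the spirit of Kato [K].

## 2. Inequalities in the velocity variable

In this section $f=f(v)\ge0$ satisfies $0<\int f(1+|v|^2+|\log f|)<\infty$ and $D<\infty$. Constants are universal unless stated otherwise. Write
$$\langle v\rangle=1+|v|,\quad\|g\|_\star^2=\int\langle v\rangle g^2,\quad\nu(v)=\int|v-v_*|f_*\,dv_*,\quad N_1(f)=\iint|v_1-v_{*1}|ff_*.$$

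Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, we have
$$\int(\sqrt F-\sqrt{F'})^2\,d\mu\le D. \tag{2.1}$$
It follows that, for every measurable $S\subset\mathbb R^3$,
$$\int_S|Q|\le2\Big(D\int_S\nu f\Big)^{1/2}+D,\qquad N\le4N_1(f)+4D. \tag{2.2}$$
For the first inequality, use $|F-F'|\le2\sqrt F\,|\sqrt F-\sqrt{F'}|+(\sqrt F-\sqrt{F'})^2$. For the second, the collision symmetry gives
$$\int F'\,\frac{|v_1-v_{*1}|}{|v-v_*|}\,d\mu=\int F|\sigma_1|\,d\mu=\frac N2,$$
and we use $F'\le2F+2(\sqrt F-\sqrt{F'})^2$.

Define the symmetric bilinear gain operator by $\int Q^+(\phi,\psi)\chi\,dv=\int\phi_*\psi\chi'\,d\mu$.

**Lemma 2.1.** $\|Q^+(\phi,\psi)\|_2\le C\|\phi\|_1\|\psi\|_{\dot H^{-1}}\le C\|\phi\|_1\|\psi\|_{6/5}$.

*Proof.* Fix $v_*$ and translate it to the origin. Then $v'=(v\cdot\omega)\omega$ with $\omega\in S^2$, and $|v|\,d\sigma=\pi^{-1}(v\cdot\omega)_+\,d\omega$, where $d\omega$ is surface measure. Let $\mathcal R\psi(\omega,r)$ be the integral of $\psi$ over the plane $v\cdot\omega=r$. Then
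$$\iint\psi(v)\chi(v')|v|\,d\sigma\,dv=\frac1\pi\int_{S^2}\!\int_0^\infty\mathcal R\psi(\omega,r)\,\chi(r\omega)\,r\,dr\,d\omega\le\frac1\pi\|\mathcal R\psi\|_2\|\chi\|_2.$$
The Fourier transform of $\mathcal R\psi(\omega,\cdot)$ is $k\mapsto\hat\psi(k\omega)$. Hence $\|\mathcal R\psi\|_2=C\|\psi\|_{\dot H^{-1}}$. Integrate against $\phi_*$ and use Sobolev's inequality. ∎

Call $f$ *normalized* if $\rho=1$, $\mathbf u=0$ and $N=1$. Jensen's inequality then gives $\nu\ge|v|$, and the triangle inequality gives $1=N\le2\nu(v)$. Therefore
$$\int|v|f\le1,\qquad\tfrac13\langle v\rangle\le\nu\le\langle v\rangle. \tag{2.3}$$
Every $f$ can be written in terms of a normalized $\tilde f$:
$$f(v)=\alpha\tilde f(\xi),\quad v=\mathbf u+c\xi,\quad c=N/\rho^2,\quad\alpha=\rho/c^3,\quad D(\tilde f)=D/N. \tag{2.4}$$

**Lemma 2.2.** *If $f$ is normalized and $S\subset\mathbb R^3$ is measurable, then*
$$\int_S\langle v\rangle f|\log f|\le CD+C\Big(\int_S\langle v\rangle f\Big)^{1/2}, \tag{2.5}$$
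$$\int\langle v\rangle f\log\langle v\rangle+\int(Q^++Q^-)|\log f|\le C(1+D). \tag{2.6}$$

*Proof.* Let $\mathbb P=F\,d\mu$, a probability measure with expectation $\mathbb E$. Its $v$-marginal is $\nu f\,dv$. Since $D<\infty$, we have $F'>0$ almost surely.

Call $\Phi\ge0$ *tame* if $\Phi\le\Phi_1+\Phi_2$, where $\Phi_i\ge0$, $\mathbb E\Phi_1\le CD$ and $\mathbb E\Phi_2^2\le C$. In that case $\mathbb E(\Phi1_\Sigma)\le C(D+\mathbb P(\Sigma)^{1/2})$ for every event $\Sigma$. Tameness is preserved by sums, by conditional expectations, and by exchanging the two particles. There are two basic examples:

* $\log_+(F/F')$, because it is at most $(1-F'/F)\log(F/F')+1$;
* $\log_+G$ whenever $G\ge0$ and $\mathbb EG\le C$, because $(\log_+G)^2\le G$.

By (2.3), it suffices to prove that $\log\langle v\rangle$, $|\log f|$ and $|\log f'|$ are tame.

*Large velocities.* Let $G=1+|v-v_*|1_{|v_*|\le2}$. For fixed $v,v_*$, the first coordinate of $v'_*$ is uniform on an interval of length $|v-v_*|$. Hence $\int G'\,d\sigma\le5$, and
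$$\mathbb E(GF'/F)\le\int FG'\,d\mu\le5.$$
Thus $\log G\le\log_+(F/F')+\log_+(GF'/F)$ is tame. Since $\int_{|v_*|\le2}f_*\ge\frac12$, for $|v|\ge4$ we have
$$\mathbb E(\log G\mid v)\ge\frac{(|v|-2)\log(|v|-1)}{2\langle v\rangle}\ge C^{-1}\log\langle v\rangle.$$
So $\log\langle v\rangle$ is tame.

*Small values of $f$.* We have $\mathbb E(\langle v\rangle^{-5}/f)\le\int\langle v\rangle^{-4}<\infty$. So $\log_-f\le\log_+(\langle v\rangle^{-5}/f)+5\log\langle v\rangle$ is tame.

*Large values of $f$.* Put $G_1=(f')^{1/2}f^{-1/6}$ and $G_2=(f'_*)^{1/2}f_*^{-1/6}$. By Lemma 2.1,
$$\mathbb EG_2=\mathbb EG_1=\int f_*\,f^{5/6}(f')^{1/2}\,d\mu\le C.$$
The identity $F^{2/3}=(F/F')(G_1G_2)^2$ shows that $\log_+F$ is tame. So is $\log_+f\le\log_+F+\log_-f_*$.

*Post-collisional values.* Use successively
$$\log_+f'\le2\log_+G_1+\tfrac13\log_+f,\qquad\log_-f'\le\log_+(F/F')+\log_-F+\log_+f'_*.\qquad∎$$

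Let $M$ be a Maxwellian with any mean velocity. Decompose $g\in L^2$ as $g^0+g^\perp$, where $g^0$ is the orthogonal projection onto $\sqrt M\operatorname{span}\{1,v,|v|^2\}$. We use the classical hard-sphere spectral gap (see [GS2, §2]): if $\|g\|_\star<\infty$ and $\varphi=g/\sqrt M$, then
$$\|g^\perp\|_\star^2\le C\int MM_*(\varphi+\varphi_*-\varphi'-\varphi'_*)^2\,d\mu. \tag{2.7}$$
By scaling, $C$ is uniform over compact sets of Maxwellians.

**Lemma 2.3.** *For each compact set of Maxwellians there are $\eta_0,C>0$ with the following property. If $M$ belongs to the set and $g=\sqrt f-\sqrt M$ satisfies $\|g\|_2\le\eta_0$, then*
$$\|g^\perp\|_\star\le C\big(\sqrt D+\|g\|_2\|g^0\|_2\big).$$

*Proof.* We have
$$\sqrt F-\sqrt{F'}=\sqrt{MM_*}\,(\varphi+\varphi_*-\varphi'-\varphi'_*)+gg_*-g'g'_*,$$
and $\|gg_*\|_{L^2(\mu)}^2\le2\|g\|_2^2\|g\|_\star^2$. By (2.1) and (2.7),
$$\|g^\perp\|_\star\le C\sqrt D+C\|g\|_2\big(\|g^0\|_2+\|g^\perp\|_\star\big).$$
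Absorb the last term. ∎

Let $M_0$ be the normalized Maxwellian. Fix a compact neighbourhood $\mathcal K$ of $M_0$ in the five-parameter family of Maxwellians.

**Proposition 2.4.** *For every normalized $f$ there is $M\in\mathcal K$ with*
$$\|\sqrt f-\sqrt M\|_\star^2\le CD. \tag{2.8}$$
*For every $f$, normalized or not,*
$$|J|\le C\big(\sqrt{ND}+D\big), \tag{2.9}$$
$$P\ge p(\tau,s)\big(1-C\sqrt{D/N}\big),\qquad\tau^{-4/3}e^{s/3}\le C\tau N. \tag{2.10}$$

*Proof.* **Step 1.** We show that normalized $f_n$ with $D(f_n)\to0$ converge to $M_0$ in $L^1(\langle v\rangle dv)$.

By Lemma 2.2, the functions $\langle v\rangle f_n$ are uniformly integrable and tight. Pass to a weakly convergent subsequence. Then $\nu_n$ converges pointwise.

For fixed $k$, the truncations $f_n^k=\min(f_n,k)1_{|v|\le k}$ are precompact in $\dot H^{-1}$. Use Lemma 2.1 and the identity $Q^+(\phi,\phi)-Q^+(\psi,\psi)=Q^+(\phi+\psi,\phi-\psi)$. They show that the functions $Q^+(f_n^k)$ are precompact in $L^2$. Their supports lie in a fixed ball, so they are also precompact in $L^1$. Moreover,
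$$\sup_n\|Q^+(f_n)-Q^+(f_n^k)\|_1\le C\sup_n\|\langle v\rangle(f_n-f_n^k)\|_1\to0\quad\text{as }k\to\infty.$$
Thus $Q^+(f_n)$ is precompact in $L^1$. By (2.2), so is $\nu_nf_n=Q^+(f_n)-Q(f_n)$. By (2.3), a subsequence of $f_n$ converges strongly in $L^1(\langle v\rangle dv)$.

The limit $f$ is normalized, and satisfies $F=F'$ by (2.1). Taking Fourier transforms gives $\hat f(k+k')=\hat f(k)\hat f(k')$ for $k\perp k'$. So the components of $v$ are independent in every orthonormal frame. By the Kac–Bernstein theorem, $f$ is an isotropic Gaussian. Hence $f=M_0$.

**Step 2: proof of (2.8).** Choose $M\in\mathcal K$ minimizing $\|\sqrt f-\sqrt M\|_2$, and let $g=\sqrt f-\sqrt M$. If $D$ is small, Step 1 shows that $\|g\|_2\le\eta_0$ and that $M$ is interior to $\mathcal K$. Differentiation in the five parameters gives $g^0=0$, and Lemma 2.3 applies. If $D$ is not small, (2.8) follows from (2.3).

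**Step 3.** Let $f$ be normalized with $D\le1$. We claim that
$$\int\langle v\rangle|f-M|+\int\langle v\rangle|f\log f-M\log M|\le C\sqrt D. \tag{2.11}$$
The first integral is bounded using (2.8) and Cauchy–Schwarz.

For the second, let $S=\{f>4M\}$. On $S$ we have $M\le f\le4g^2$, so $\int_S\langle v\rangle f\le CD$. Thus (2.5) bounds $\int_S\langle v\rangle f|\log f|$ by $C\sqrt D$. Cauchy–Schwarz gives the same bound for $\int_S\langle v\rangle M|\log M|$. Outside $S$, the mean value theorem for $z\mapsto z^2\log z^2$ gives $|f\log f-M\log M|\le C|g|M^{1/4}$. Another use of (2.8) proves (2.11).

It follows that the density, mean velocity and specific entropy of $M$ satisfy
$$|\rho_M-1|+|\mathbf u_M|+|s_M-s|\le C\sqrt D.$$
Since $\int vM\log M=\mathbf u_M\int M\log M$, we obtain $|J|\le C\sqrt D$. Also $f\ge M+2\sqrt M\,g$, so
$$P\ge p(1/\rho_M,s_M)-C\sqrt D\ge p(1,s)(1-C\sqrt D).$$

If $f$ is normalized and $D\ge1$, then $|J|\le CD$ by (2.5), and the lower bound on $P$ is trivial. In all cases $s\le C$, because $\int|v|f\le1$.

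This proves (2.9) and (2.10) for normalized $f$. The general case follows from (2.4), because
$$J=N\tilde J,\qquad\frac P{p(\tau,s)}=\frac{\tilde P}{p(1,\tilde s)},\qquad\tau^{-4/3}e^{s/3}=\tau Ne^{\tilde s/3}.\qquad∎$$

## 3. Proof of Theorem 4

**Lemma 3.1.** *Let $0\le b\in C([0,t];L^1(\mathbb R\times\mathbb R^3))$ have mass at most $m$ at each time. If $(\partial_t+v_1\partial_x)b=q\in L^1$, then*
$$\int_0^t\!\!\int N_1(b)\le4m\,(m+\|q\|_1).$$

*Proof.* Divide $[0,t]$ into at most $1+\|q\|_1/m$ intervals, on each of which $q$ has $L^1$ norm at most $m$. On one such interval, integration along characteristics gives $b(t',x,v)\le b^\sharp(x-t'v_1,v)$ for some $b^\sharp$ with $\|b^\sharp\|_1\le2m$. The map $(t',x)\mapsto(x-t'v_1,x-t'v_{*1})$ has Jacobian $|v_1-v_{*1}|$. So the interval contributes at most $\|b^\sharp\|_1^2\le4m^2$. ∎

The entropy bound controls $\iint\langle v\rangle^2f$ and $\int(\rho\log\rho-\rho+1)$. In particular,
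$$\sup_{t\le T}\int_I\rho\,dx\to0\quad\text{as }|I|\to0,\text{ at a rate depending only on }E. \tag{3.1}$$

Let $0\le\zeta\le1$ be smooth and supported in a proper subinterval of $\Omega$. Put
$$m=\sup_{t\le T}\int\zeta\rho\,dx,\qquad D_\zeta=\int_0^t\!\!\int_{\operatorname{supp}\zeta}D\le\varepsilon E.$$
For $1\le k\le\infty$, define
$$b_k=\min(f,k\langle v\rangle^{-5}),\quad S_k=\{f<k\langle v\rangle^{-5}\},\quad Z_k=\int_{S_k}\nu f\,dv,\quad z(k)=\int_0^t\!\!\int\zeta^2Z_k.$$
Since $Z_k\le Ck\int\langle v\rangle f$, we have $z(k)\le Ck$.

By (S1), $f$ is locally absolutely continuous along almost every characteristic, with derivative $Q/\varepsilon$. Hence, along characteristics,
$$(\partial_t+v_1\partial_x)(\zeta b_k)=v_1\zeta'b_k+\varepsilon^{-1}\zeta1_{S_k}Q.$$
Whenever $z(k)<\infty$, (2.2) shows that the right side is integrable. Lemma 3.1 then gives
$$\int_0^t\!\!\int\zeta^2N_1(b_k)\le C_\zeta+\frac{8m}\varepsilon\sqrt{z(k)D_\zeta}, \tag{3.2}$$
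where $C_\zeta$ depends only on $\zeta,T,E$.

**Step 1: a pointwise bound.** Let $\beta=5/9$. We claim that, for finite $k$ and a.e. $(t,x)$,
$$Z_k\le CD+C\sum_{j\ge0}2^{-\beta j}N_1(b_{2^jk}). \tag{3.3}$$
Let $d_0$ be a small universal constant. If $D\ge d_0N$, then $Z_k\le N\le D/d_0$. Otherwise write $f$ as in (2.4), and let $M\in\mathcal K$ be given by (2.8) for $\tilde f$. Put
$$R=1+|\mathbf u|+c,\qquad\Lambda=\alpha R^5.$$

Since $\langle v\rangle\le R\langle\xi\rangle$, for $k'\ge\Lambda$ we have $b_{k'}\ge\alpha\min(\tilde f,\langle\xi\rangle^{-5})$. The number $N_1(\min(M,\langle\xi\rangle^{-5}))$ has a positive lower bound on $\mathcal K$. Also $\|\langle\xi\rangle(\tilde f-M)\|_1\le C\sqrt{d_0}$. So, for small $d_0$,
$$N\le CN_1(b_{k'})\quad\text{for all }k'\ge\Lambda. \tag{3.4}$$

On $S_k$ we have $\tilde f\le(k/\Lambda)(R/\langle v\rangle)^5$. Since $R\le\langle v\rangle+c\langle\xi\rangle$,
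$$\frac R{\langle v\rangle}\le1+\frac{\langle\xi\rangle}{|\xi+\mathbf u/c|}.$$
Where $\tilde f>4M$, use $\tilde f\le4(\tilde f^{1/2}-M^{1/2})^2$. Elsewhere use $\tilde f\le(4M)^{1-\beta}\tilde f^\beta$. This gives
$$\frac{Z_k}N\le C\frac DN+C\Big(\frac k\Lambda\Big)^\beta\int\langle\xi\rangle M^{1-\beta}\Big(1+\frac{\langle\xi\rangle}{|\xi+\mathbf u/c|}\Big)^{5\beta}d\xi.$$
The integral is bounded uniformly in $\mathbf u/c$, because $5\beta<3$. Since also $Z_k\le N$, we get $Z_k\le CD+CN\min(1,k/\Lambda)^\beta$. Take the least $j\ge0$ with $2^jk\ge\Lambda$ and apply (3.4). This proves (3.3).

**Step 2: finiteness.** In this step constants may depend on $\varepsilon$ and $\zeta$. By (3.2) and (3.3),
$$z(k)\le C+C\sum_{j\ge0}2^{-\beta j}\sqrt{z(2^jk)}.$$
Let $\Gamma(\gamma)=\sup_{1\le k<\infty}k^{-\gamma}z(k)$. We know that $\Gamma(1)<\infty$. Since $\beta>\frac12$,
$$\Gamma(\gamma/2)\le C+C\sqrt{\Gamma(\gamma)}\qquad(0<\gamma\le1),$$
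with $C$ independent of $\gamma$. So the sequence $\Gamma(2^{-n})$ is bounded, and hence so is $z(k)$. By monotone convergence, $z(\infty)=\iint\zeta^2N<\infty$.

**Step 3: the uniform bound.** We may now take $k=\infty$ in (3.2). Together with the second inequality in (2.2), this gives
$$z(\infty)\le C_\zeta+32m\varepsilon^{-1}\sqrt{z(\infty)D_\zeta},\qquad\text{so}\qquad z(\infty)\le2C_\zeta+(32m)^2\varepsilon^{-2}D_\zeta.$$
Choose finitely many cutoffs with $\sum\zeta^2\ge1$ on $K$, such that each point lies in at most two supports. By (3.1), we can take the supports so short that $2(32m)^2\le\kappa$ for each cutoff. Summing gives the first inequality in (1.3).

Finally, (2.9) gives, with a universal constant,
$$\int_0^t\!\!\int_K|J|\le C\Big(\varepsilon\int_0^t\!\!\int_KN\Big)^{1/2}\mathcal D(t)^{1/2}+C\varepsilon\mathcal D(t).$$
Apply the first inequality with a smaller $\kappa$, and use $\varepsilon\mathcal D\le\sqrt{E\varepsilon\mathcal D}$. This proves the second. ∎

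## 4. Balance laws in the mass coordinate

Let $f$ be a solution with $H(f_0|M_{\rm w})\le E$. By (1.2) and lower semicontinuity, Theorem 4 applies to $f$. By (S2), there is a continuous function $y\in W^{1,1}_{\rm loc}$ with
$$y_x=\rho,\qquad y_t=-\rho u,\qquad y(0,0)=0.$$
In the wall case $y(t,0)=0$ and $y(t,1)=1$. In the periodic case $y(t,x+1)=y(t,x)+1$.

From now on, functions of $(t,y)$ inside $x$-integrals are evaluated at $(t,y(t,x))$. Relations involving $d/dt$ are understood in integrated form, between $0$ and almost every $t$.

**Lemma 4.1.** *Let $\Phi(t,y,x)$, $\psi(t,y)$ and $w(t,y)$ be smooth, and let $\lambda\ge0$.*

**(a)** *In the periodic case assume $\Phi(t,y+1,x+1)=\Phi(t,y,x)$. Then*
$$\frac d{dt}\int\rho\Phi\,dx=\int\rho(\Phi_t+u\Phi_x)\,dx.$$

**(b)** *Assume $\psi_y\ge0$. Assume that $\psi-\lambda y$ is periodic in the periodic case, and vanishes at $y=0,1$ in the wall case. Then $\psi_y\rho P$ is integrable, and*
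$$\frac d{dt}\int\rho u(\psi-\lambda x)\,dx\ge\int\big[\rho u\psi_t+\psi_y\rho P-\lambda(\rho u^2+P)\big]dx-\lambda\mathfrak m_t(\Omega).$$

**(c)** *Assume that $w$ is periodic in the periodic case, and vanishes near $y=0,1$ in the wall case. Then*
$$\frac d{dt}\int w\rho s\,dx=\int\big[w_t\rho s-w_yJ+\varepsilon^{-1}wD\big]dx.$$

*Proof.* Let $j=\rho u$ and $\Pi=\rho u^2+P+\mathfrak m$. In the wall case, reflect across the walls, taking $\rho,\Pi$ even and $j,\ y-x$ odd. The continuity equation persists by (S2).

The momentum equation also persists. Indeed, for a test function $a(t)$, the measure $\int a\Pi\,dt$ has its $x$-derivative in $L^1(0,1)$. It is therefore a $W^{1,1}(0,1)$ function. So we may integrate by parts against any smooth function vanishing at $0$ and $1$, and this is what the reflected equation requires.

Mollify in $x$ with an even nonnegative kernel of width $\eta$. The functions $\rho^\eta,j^\eta,\Pi^\eta,y^\eta$ satisfy the same linear equations and boundary relations. Hence
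$$\frac d{dt}\int\rho^\eta\Phi(t,y^\eta,x)=\int\rho^\eta\Phi_t+j^\eta\Phi_x,$$
and (a) follows as $\eta\to0$. Similarly,
$$\frac d{dt}\int j^\eta\big(\psi(t,y^\eta)-\lambda x\big)=\int j^\eta\psi_t+\psi_y\big(\rho^\eta\Pi^\eta-(j^\eta)^2\big)-\lambda\Pi^\eta.$$
By Cauchy–Schwarz,
$$\rho^\eta\Pi^\eta-(j^\eta)^2\ge\rho^\eta(\rho u^2+P)^\eta-(j^\eta)^2\ge0.$$
The middle expression tends to $\rho P$ almost everywhere. Fatou's lemma proves (b).

For (c), note that $w(t,y(t,x))$ is supported in a compact set $K\subset\Omega$, by (3.1). For each $v$, it is absolutely continuous along almost every characteristic, with derivative $w_t+w_y\rho(v_1-u)$.

Let $T_k$ denote truncation to $[-k,k]$. Apply the product rule along characteristics to $w\,fT_k(\log f)$. Every term is integrable by Theorem 4, since $\rho|v_1-u|\le\nu$. Use $\int Q\,dv=\int(v_1-u)f\,dv=0$, and take $\alpha$ from (2.4). The flux term and the collision term then become
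$$w_y\int\rho(v_1-u)f\,\big[T_k(\log f)-T_k(\log\alpha)\big]dv,$$
$$\frac w\varepsilon\int Q\,\big[T_k(\log f)-T_k(\log\alpha)+1_{|\log f|<k}\big]dv.$$
Both brackets are bounded in modulus by $1+|\log(f/\alpha)|$. By (2.6) and scaling,
$$\int(Q^++Q^-)\big(1+|\log(f/\alpha)|\big)dv\le C(N+D)\in L^1((0,T)\times K).$$
By dominated convergence, the two terms tend to $w_yJ$ and to $\varepsilon^{-1}w\int Q\log(f/\alpha)\,dv=-\varepsilon^{-1}wD$. The multiple of $\rho$ in the definition of $\rho s$ is handled by (a). ∎

## 5. The stability inequality

A *comparison flow* consists of a smooth flow map $\bar X$ and smooth positive functions $\bar p,\bar\theta$ of $(t,y)$, for $0\le t\le T$. In the wall case we require $\bar\theta=1$ within some distance $\eta>0$ of $y=0$ and $y=1$. Put
$$\bar u=\bar X_t,\qquad\bar\tau=\bar\theta/\bar p,\qquad\bar s=\tfrac52\log\bar\theta-\log\bar p,\qquad\bar M=M_{1/\bar\tau,\bar u,\bar\theta}.$$
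Its residual $r=(r_1,r_2,r_3,r_4)$ in the Euler equations is
$$r_1=\bar X_y-\bar\tau,\quad r_2=\bar u_t+\bar p_y,\quad r_3=\bar p_t+\frac{5\bar p}{3\bar\tau}\bar u_y,\quad r_4=\bar\theta_t+\tfrac23\bar p\,\bar u_y.$$
Choose constants $A,B,L$ such that
$$A^{-1}\le\bar X_y,\ \bar p,\ \bar\theta\le A,\qquad|\bar u|\le A,\qquad\max(-\bar u_y,\ \bar p_t,\ \bar\theta_t)\le A,$$
$$|\bar u_y|+|\bar p_t|+|\bar\theta_t|\le B,\qquad|\bar u_y|+|\bar\theta_y|\le L.$$
With $h=h(f|\bar M)$ and $\mathfrak m_0=0$, define
$$\mathcal E(t)=\int\bar\theta h\,dx+\tfrac12\mathfrak m_t(\Omega),\qquad W(t)=\int\rho(\bar X-x)^2\,dx.$$

**Proposition 5.1.** *Every solution with $H(f_0|M_{\rm w})\le E$ satisfies*
$$\operatorname*{ess\,sup}_{t\le T}(\mathcal E+W)+\mathcal D(T)\le C_1\big(\mathcal E(0)+W(0)\big)+C_2\|r\|^2_{L^2(dt\,dy)}+C_3\,\varepsilon L^2.$$
*Here $C_1$ depends only on $A,T$, and $C_2$ only on $A,B,T$. The constant $C_3$ depends only on $A,T,E$, an upper bound for $L$, and $\eta$ in the wall case.*

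In this section $C$ depends only on $A$. Direct computation gives
$$\bar\theta h=\tfrac12\int|v-\bar ue_1|^2f\,dv-\bar\theta\rho(s-\bar s)-\tfrac52\bar\theta\rho+\bar p. \tag{5.1}$$
Set
$$\mathsf A(v)=(v_1-\bar u)^2-\tfrac13|v-\bar ue_1|^2,\qquad\mathcal L=\tfrac23\bar p\,\rho(s-\bar s)-\frac{5\bar p}{3\bar\tau}(1-\bar\tau\rho).$$

**Lemma 5.2.** *At almost every $(t,x)$, and for each $\kappa>0$,*
$$\int\langle v\rangle^2|f-\bar M|\,dv\le C(h+\sqrt h),\qquad1\le C(\rho+h),\qquad\rho(u-\bar u)^2\le2\bar\theta h, \tag{5.2}$$
$$\rho|s-\bar s|+|1-\bar\tau\rho|\le C(h+\sqrt{\rho h}),\qquad\rho(s-\bar s)_+\le\kappa h+C_\kappa\rho, \tag{5.3}$$
$$\Big|\int\mathsf Af\,dv\Big|\le C(h+\sqrt D), \tag{5.4}$$
$$\rho(P-\bar p)-\mathcal L\ge-C\sqrt{\rho D}. \tag{5.5}$$

*Proof.* Let $g=\sqrt f-\sqrt{\bar M}$, so that $\|g\|_2^2\le h$. Let
$$S=\big\{f>\bar M\exp\big(2+|v-\bar ue_1|^2/4\bar\theta\big)\big\}.$$
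The definition of $h$ gives $\int_S\langle v\rangle^2f\le Ch$. Outside $S$ we have $\sqrt f+\sqrt{\bar M}\le C\bar M^{1/4}$. Cauchy–Schwarz now gives the first bound in (5.2), and the second follows from it. The third follows from
$$\bar\theta h=\tfrac12\rho(u-\bar u)^2+\bar\theta\,h(f|M_{1/\bar\tau,u,\bar\theta}).$$

By (5.1), the quantity $\bar\theta\rho(s-\bar s)+\bar\theta h$ is a moment of $f-\bar M$ of order at most two. So is $1-\bar\tau\rho$. Hence (5.2) gives the first bound in (5.3). For the second, the inequality $h(f|M_{\kappa,0,1/\kappa})\ge0$ yields
$$\rho s\le\kappa\Big(1+\tfrac12\int|v|^2f\,dv\Big)+C_\kappa\rho\le C\kappa h+C_\kappa\rho.$$
Then replace $\kappa$ by $\kappa/C$.

If $h\ge\eta_0^2$, then (5.4) follows from (5.2). Otherwise Lemma 2.3 gives $\|g^\perp\|_2\le C(\sqrt D+h)$. The function $\mathsf A\sqrt{\bar M}$ is orthogonal to $\sqrt{\bar M}\operatorname{span}\{1,v,|v|^2\}$, so
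$$\int\mathsf Af=2\int\mathsf A\sqrt{\bar M}\,g^\perp+\int\mathsf Ag^2.$$
On $S$ we have $g^2\le f$. Outside $S$ we have $g^2\le|g||g^0|+C\bar M^{1/4}|g^\perp|$. Thus $\int\langle v\rangle^2g^2\le Ch+C\|g^\perp\|_2$, which proves (5.4).

Inequality (5.5) is clear if $\rho=0$. Otherwise put
$$\ell=\bar p+\tau\mathcal L=\bar p\big[1+\tfrac23(s-\bar s)-\tfrac53(\tau/\bar\tau-1)\big].$$
We must show that $P\ge\ell-C\sqrt{\tau D}$, and we may assume $\ell>0$. Convexity of $p$ gives $\ell\le p(\tau,s)$. By (2.10) and $P\ge0$, it follows that $P\ge\ell(1-C\sqrt{D/N})$. Solving the definition of $\ell$ for $s$ gives $s\ge(\ell+\tau)/C-C$. Therefore
$$\ell^2\le C\tau^{-4/3}e^{s/3}\le C\tau N,$$
and the claim follows. ∎

*Proof of Proposition 5.1.* **Step 1: the differential inequality.** Let $\lambda=A\sup(\bar u_y)_-$, so that $\lambda\le\min(A^2,AL)$. Set
$$a=\bar u_y+\lambda\bar X_y\in[0,CL],\qquad\phi=\bar u+\lambda(\bar X-x),\qquad V=\int\rho(\bar X-x)(u-\bar u)\,dx.$$
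By (5.1), $\mathcal E-\lambda V=I_1+I_2+I_3+I_4$, where
$$I_1=\tfrac12\iint|v|^2f+\tfrac12\mathfrak m_t(\Omega)-\int\bar\theta\rho s,\qquad I_2=-\int\rho u\phi,\qquad I_3=\int\bar p,$$
$$I_4=\int\rho\big[\tfrac12\bar u^2+\bar\theta\bar s-\tfrac52\bar\theta+\lambda(\bar X-x)\bar u\big].$$

We have $H(f|M_{\rm w})=\frac12\iint|v|^2f-\int\rho s-\frac32$. So (1.2) and Lemma 4.1(c), with $w=\bar\theta-1$, give
$$\dot I_1\le\int\big[-\bar\theta_t\rho s+\bar\theta_yJ-\varepsilon^{-1}\bar\theta D\big].$$
Lemma 4.1(b), with $\psi=\bar u+\lambda\bar X$, gives
$$\dot I_2\le\int\big[-(\bar u_t+\lambda\bar u)\rho u-a\rho P+\lambda(\rho u^2+P)\big]+\lambda\mathfrak m_t(\Omega).$$
The chain rule and Lemma 4.1(a) give
$$\dot I_3=\int[\bar p_t-\bar p_y\rho u],\qquad\dot I_4=\int\rho\big[\phi\bar u_t+\bar\theta_t\bar s-\bar\tau\bar p_t+\lambda(\bar u-u)\bar u\big].$$
Add these four relations and the identity
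$$0=\int\partial_x(\bar p\phi)\,dx=\int\big[\bar p_y\rho\phi+\bar p(a\rho-\lambda)\big].$$
The result is
$$\frac d{dt}(\mathcal E-\lambda V)+\frac1\varepsilon\int\bar\theta D\le\int\big[\mathcal G+r_2\rho(\phi-u)+\bar\theta_yJ\big]+\lambda\mathfrak m_t(\Omega), \tag{5.6}$$
where
$$\mathcal G=-\bar\theta_t\rho(s-\bar s)+\bar p_t(1-\bar\tau\rho)-a\rho(P-\bar p)+\lambda\big[P-\bar p+\rho(u-\bar u)^2\big].$$

**Step 2: a pointwise bound.** We show that
$$\mathcal G\le Ch+C_B\,\rho|r|^2+CL\sqrt{(1+\rho)D}, \tag{5.7}$$
where $C_B$ depends only on $A$ and $B$.

Suppose first that $|r|\le1$. By (5.1),
$$P-\bar p+\rho(u-\bar u)^2-\bar\tau\mathcal L=\tfrac23\bar\theta h+\int\mathsf Af\,dv.$$
Using $\bar u_y=a-\lambda\bar\tau-\lambda r_1$, we obtain the identity
$$\mathcal G=-a\big[\rho(P-\bar p)-\mathcal L\big]+\lambda\Big[\tfrac23\bar\theta h+\int\mathsf Af\,dv\Big]-\lambda r_1\mathcal L+r_3(1-\bar\tau\rho)-r_4\rho(s-\bar s).$$
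Apply (5.5) to the first term and (5.4) to the second. By (5.3), the remaining terms are at most $C|r|(h+\sqrt{\rho h})\le Ch+C\rho|r|^2$. This proves (5.7) in this case.

Suppose now that $|r|>1$. The four terms in the definition of $\mathcal G$ are bounded above, respectively, by
$$A\rho(s-\bar s)_-+B\rho(s-\bar s)_+,\qquad A+C_B\rho,\qquad C_B\rho,\qquad C(1+h).$$
Use (5.2), and (5.3) with $\kappa=1/(1+B)$. They give $\mathcal G\le Ch+C_B\rho$, which implies (5.7).

**Step 3: Gronwall's lemma.** By (5.2) and Lemma 4.1(a),
$$|\lambda V|\le\tfrac12\mathcal E+\lambda^2W,\qquad\dot W=-2V\le W+2\mathcal E,$$
$$\int r_2\rho(\phi-u)\le\int\rho r_2^2+C(\mathcal E+W).$$
So $\mathcal F=\mathcal E-\lambda V+(1+\lambda^2)W$ is comparable to $\mathcal E+W$, with constants depending only on $A$.

By (3.1), $\bar\theta_y(t,y(t,x))$ is supported in a compact set $K\subset\Omega$ depending only on $E$ and $\eta$. In the periodic case take $K=\Omega$. Since $\rho\,dx=dy$, inequalities (5.6) and (5.7) give
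$$\mathcal F(t)+\frac{\mathcal D(t)}A\le\mathcal F(0)+C\int_0^t\mathcal F+C_B\|r\|_{L^2}^2+CL\sqrt{T\varepsilon\mathcal D(t)}+L\int_0^t\!\!\int_K|J|.$$
Apply Theorem 4 with $\kappa$ so small that $\kappa L\le1/(4A)$. By Young's inequality, the last two terms are at most $\mathcal D(t)/(2A)+C_3\varepsilon L^2$. Gronwall's lemma completes the proof. ∎

## 6. Proofs of Theorems 1–3

We need a rule for changing the reference Maxwellian. Let $M_1,M_2$ have parameters $U_1,U_2$ in a fixed compact set. Then
$$h(f|M_1)\le C\,h(f|M_2)+C\min(1,\rho)\,|U_1-U_2|^2. \tag{6.1}$$
To see this, write
$$h(f|M_1)=h(f|M_2)+h(M_2|M_1)+\int(f-M_2)\log(M_2/M_1)\,dv.$$
The first bound in (5.2) gives (6.1) without the factor $\min(1,\rho)$. The second bound in (5.2) allows us to insert that factor.

The relative entropies in Theorems 1–3 are lower semicontinuous in $t$. It therefore suffices to bound their essential suprema.

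### Approximation of a shock-free flow

Almost everywhere, the Euler flow satisfies
$$p^E_t=-\frac{5p^E}{3\tau^E}u^E_y,\qquad\theta^E_t=-\tfrac23p^Eu^E_y.$$
Thus $-u^E_y$, $p^E_t$ and $\theta^E_t$ are bounded above.

In the wall case, reflect the flow across the walls, taking $X-y$ odd and $p^E,\theta^E$ even. Translate time by a small $t_0>0$. Mollify $X,p^E,\theta^E$ in $(t,y)$ with a nonnegative kernel that is even in $y$ and has width $\eta\le t_0/2$. Call the results $\bar X,\bar p,\theta^\eta$. Put
$$\bar\theta=1+\chi_\eta(y)(\theta^\eta-1).$$
In the periodic case $\chi_\eta=1$. In the wall case $\chi_\eta$ is a smooth cutoff with values in $[0,1]$. It vanishes within distance $\eta$ of the walls, and equals one beyond distance $2\eta$.

This is a comparison flow, and it has the following properties.

* $A$ can be chosen independently of $t_0$ and $\eta$.
* For fixed $t_0$, $B$ can be chosen independently of $\eta$.
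* For fixed $t_0$, $r\to0$ boundedly and almost everywhere as $\eta\to0$.
* With $\bar U=(\bar\tau,\bar u,\bar\theta)$, the error $\omega=\sup_{t\le T}\big(\|\bar U-U\|_2^2+\|\bar X-X\|_\infty^2\big)$ tends to zero as $t_0,\eta\to0$.

Let $H_0=H(f_0|M^E(0))$, and suppose $H_0\le1$. By (6.1), $H(f_0|M_{\rm w})$ is bounded by a constant $E$ depending only on the Euler flow. Define
$$\Delta(t)=\int\min(1,\rho)\,\big|\bar U(t,y(t,x))-U(t,Y(t,x))\big|^2dx.$$
By (6.1),
$$H(f(t)|M^E(t))\le C\big(\mathcal E(t)+\Delta(t)\big),\qquad\mathcal E(0)\le C\big(H_0+\Delta(0)\big). \tag{6.2}$$
Pinsker's inequality gives $\|y(0,\cdot)-Y(0,\cdot)\|_\infty^2\le2H_0$. Hence
$$W(0)\le C(H_0+\omega). \tag{6.3}$$

Let $\tilde U(t,y)$ be any Lipschitz function, periodic in the periodic case. Insert $\tilde U(t,y)$ and $\tilde U(t,Y)$ in the definition of $\Delta$, and use $|y-Y|\le C|X(t,y)-x|$. This gives
$$\Delta(t)\le C\Big(\omega+\|U(t)-\tilde U(t)\|_2^2+\|\tilde U_y\|_\infty^2\big(W(t)+\omega\big)\Big). \tag{6.4}$$

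### Proof of Theorem 1

Let $\operatorname{Lim}$ denote the iterated upper limit as first $\varepsilon\to0$, then $\eta\to0$, then $t_0\to0$.

By (6.3), $\operatorname{Lim}W(0)=0$. Lipschitz functions are dense in $C([0,T];L^2)$, so (6.4) gives $\operatorname{Lim}\Delta(0)=0$. By (6.2), $\operatorname{Lim}\mathcal E(0)=0$.

Now apply Proposition 5.1. Its last term vanishes as $\varepsilon\to0$, and its residual term then vanishes as $\eta\to0$. The constant $C_1$ is independent of all three parameters. Therefore
$$\operatorname{Lim}\Big[\operatorname*{ess\,sup}_{t\le T}(\mathcal E+W)+\mathcal D(T)\Big]=0.$$
By (6.4) and density again, $\operatorname{Lim}\operatorname*{ess\,sup}_{t\le T}\Delta=0$. The theorem follows from (6.2), since $H(f^\varepsilon|M^E)$ and $\mathcal D^\varepsilon$ do not depend on $\eta$ or $t_0$. The weighted $L^1$ convergence follows from (5.2). ∎

### Proof of Theorem 2

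If $H_0\ge1$, the estimate follows from (1.2) and (6.1). So let $H_0\le1$.

There are no walls and $U$ is Lipschitz. Hence $A,B,L$, and with them $C_1,C_2,C_3$, can be chosen independently of $t_0$ and $\eta$. Take $\tilde U=U$ in (6.4). Then Proposition 5.1 and (6.2)–(6.4) give
$$\sup_{t\le T}H(f(t)|M^E(t))+\mathcal D(T)\le C\big(H_0+\varepsilon+\omega+\|r\|_{L^2}^2\big).$$
Let $\eta\to0$ and then $t_0\to0$, with $\varepsilon$ fixed. ∎

### Proof of Theorem 3

We first show that every smooth acoustic solution with $\int\hat\rho\,dx=0$ satisfies
$$\limsup_{\varepsilon\to0}\ \delta^{-2}\sup_{t\le T}H(f^\varepsilon(t)|M^\delta(t))\le C_T\limsup_{\varepsilon\to0}\ \delta^{-2}H(f_0^\varepsilon|M^\delta(0)), \tag{6.5}$$
where $C_T$ depends only on $T$. We may assume that the right side is finite.

By (6.1) and (1.2), $H(f^\varepsilon(t)|M_{\rm w})=O(\delta^2)$. Hence $\|\rho-1\|_1+\|\rho u\|_1=O(\delta)$, and so $\|y-x\|_\infty=O(\delta)$ on $[0,T]$.

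Regard the acoustic fields as functions of $(t,y)$. Define $\hat X$ by $\hat X_y=-\hat\rho$, $\hat X_t=\hat u$ and $\hat X(0,0)=0$. Use the comparison flow
$$\bar X=y+\delta\hat X,\qquad\bar p=1+\delta(\hat\rho+\hat\theta),\qquad\bar\theta=1+\delta\chi_\eta\hat\theta.$$
For fixed $\eta$ and small $\delta$, we may take $A=B=2$ and $L=C_\eta\delta\le1$. The residuals are
$$r_1=\delta(1-\chi_\eta)\hat\theta+O(\delta^2),\quad r_2=0,\quad r_3=O(\delta^2),\quad r_4=-\delta(1-\chi_\eta)\hat\theta_t+O(\delta^2).$$
Thus $\|r\|_{L^2}^2=O(\eta\delta^2+\delta^4)$ and $\varepsilon L^2=o(\delta^2)$.

The parameters of $\bar M(t,y(t,x))$ and of $M^\delta(t,x)$ differ by $O(\delta^2)+O(\delta)(1-\chi_\eta(y))$. By (6.1), passing from one relative entropy to the other costs a universal factor and an error $O(\eta\delta^2+\delta^4)$. Finally, at time zero,
$$\bar X(0,y)-x=\int_0^x(\rho-1-\delta\hat\rho)\,dx'+O(\delta^2).$$
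Pinsker's inequality therefore gives $W(0)\le4H(f_0^\varepsilon|M^\delta(0))+O(\delta^4)$. Apply Proposition 5.1, divide by $\delta^2$, and let $\varepsilon\to0$ and then $\eta\to0$. This proves (6.5).

Now take bounded initial data. By d'Alembert's formula, the acoustic solution is bounded and belongs to $C([0,T];L^2)$. Reflection and mollification in $x$ approximate it in this space by smooth acoustic solutions. By (6.1), replacing it with such an approximation changes $\delta^{-2}H$ by at most a universal factor and a multiple of the squared $L^2$ distance. Apply (6.5) to the approximations, and let that distance tend to zero. ∎
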